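\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{THEOREM}{Theorem}
\renewcommand{\theTHEOREM}{\Alph{THEOREM}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\BN}{BN}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}
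\title[Categorified skein homology of hyperbolic 3-manifolds]{Finiteness of categorified skein homology for closed hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the derived skein homology attached to the categorified Temperley--Lieb category is finitely generated in each bidegree for every closed oriented hyperbolic 3-manifold, Haken or not. The proof converts cycles into families of surfaces and applies min-max theory. It also gives a vanishing range which grows exponentially with the injectivity radius.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Crane and Frenkel \cite{CF} asked for homological refinements of the quantum invariants of links and of 3-manifolds. For links and $\mathfrak{sl}_2$ these exist. Khovanov \cite{Kh} categorified the Jones polynomial, the Jones--Wenzl projectors were categorified in \cite{CoKr,FSS,Roz}, and Stroppel and Sussan \cite{SS} treated tangles with arbitrary colours using category $\mathcal O$. They point to the Reshetikhin--Turaev and Turaev--Viro invariants of 3-manifolds as the next goal. They also name the obstacle: these invariants are sums over all colours, and the sums are finite only at a root of unity.

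One response is to categorify at a root of unity, see \cite{QRSW}. Another is to keep $q$ generic and to obtain finiteness from the geometry of the manifold. For numerical invariants, Frohman and Kania-Bartoszynska \cite{FKB} extracted a power series from the Turaev--Viro sum of an efficient ideal triangulation, and this series is the 3D index \cite{GV}. On the categorified side, Hogancamp, Rose and Wedrich \cite{HRW} constructed the categories which a Turaev--Viro theory at generic $q$ should attach to surfaces with boundary.

For a closed 3-manifold $M$ there is a natural candidate. The Temperley--Lieb category is categorified by Bar-Natan's dotted surfaces in a ball \cite{BN}. Surfaces in $M$ modulo these local relations form the skein module of Asaeda and Frohman \cite{AF}, see also \cite{Kai}. Its derived version is the blob homology of Morrison and Walker \cite{MW}. We use surfaces which bound a shaded region, as is appropriate for the even part of the theory, and obtain abelian groups $\BN_{k,j}(M)$ with homological degree $k\geq0$ and quantum degree $j$. They are invariants of $M$ by construction. However, they are the homology groups of a complex of uncountable rank, so the question of finiteness remains. We answer it for all closed hyperbolic manifolds.

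\begin{THEOREM}\label{main}
Let $M$ be a closed oriented hyperbolic 3-manifold with injectivity radius $\rho$.
\begin{enumerate}[(i)]
\item The group $\BN_{k,j}(M)$ is finitely generated for all $k$ and $j$.
\item If $j+4k<\cosh\rho-1$ and $(k,j)\neq(0,0)$, then $\BN_{k,j}(M)=0$.
\end{enumerate}
In particular, $\sum_{k,j}\operatorname{rk}\BN_{k,j}(M)\,q^jt^k$ is a well-defined element of $\Z((q))[[t]]$.
\end{THEOREM}

The closest earlier result is the case $k=0$. The underived module is spanned by dotted incompressible surfaces \cite{AF}, and a closed hyperbolic manifold has finitely many of these in each degree, up to isotopy. The higher groups are not controlled by incompressible surfaces. Indeed, we show that $\BN_1(M)$ is non-zero even when $M$ is not Haken. We also show that (i) fails for the 3-torus.

Theorem~\ref{main} may be compared with the finiteness theorem of Gunningham, Jordan and Safronov \cite{GJS} for skein modules of links; for derived skein modules of links see \cite{Bai}. That theorem holds for all closed 3-manifolds and rests on deformation quantization. Our argument is geometric and has three steps.
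\begin{enumerate}[(a)]
\item A class of bidegree $(k,j)$ can be represented by surfaces whose components of genus at least two have total Euler characteristic at least $-(j+4k)$.
\item Such a representative defines a $k$-parameter family of singular surfaces. By the Simon--Smith min-max theorem and the Gauss--Bonnet formula, the family can be isotoped to have bounded area.
\item Cycles of bounded area span a finitely generated group.
\end{enumerate}
The min-max theorem, recalled as Theorem~\ref{minmax}, is the only deep result which we quote.

Theorem~\ref{main} falls short of a categorification of a numerical invariant. We do not prove that $\BN_{k,j}(M)$ vanishes for fixed $j$ and large $k$. We therefore cannot set $t=-1$, and we claim no identity with a state sum.

\subsection*{Overview of the paper}
Section~\ref{secskein} defines the homology. Section~\ref{secblob} computes it by a smaller complex and carries out step (a). Step (b) occupies Section~\ref{secarea}. Section~\ref{secfinite} contains step (c) and the proof of Theorem~\ref{main}. The non-vanishing results are in Section~\ref{secex}.

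\section{Skein homology of surfaces}\label{secskein}

Throughout, $M$ is a closed connected oriented irreducible Riemannian 3-manifold other than $S^3$. A \emph{ball} is a smoothly embedded closed 3-ball.

\subsection{Surfaces and local relations}
A \emph{surface} $S$ is the boundary of a compact smooth region $\Omega\subset M$, together with the shading $\Omega$ and a finite set of dots on $\partial\Omega$. When we say that two surfaces agree on a set, we include the dots and the shading. There are two empty surfaces, given by $\Omega=\emptyset$ and $\Omega=M$. Put
\[
\deg S=-\chi(S)+2\,\#\{\text{dots}\},\qquad
\chi_-(S)=\sum_{S'}\max(0,-\chi(S')),
\]
where $S'$ runs over the components of $S$. Let $\cF$ be the free graded abelian group on the set of surfaces. Isotopic surfaces are not identified.

Let $\mathcal A=\Z[x]/(x^2)$ be Khovanov's Frobenius algebra, with trace $\epsilon(1)=0$, $\epsilon(x)=1$. We call $S$ \emph{transverse} to a ball $b$ if it meets $\partial b$ transversally and has no dots there. Then $S\cap b$ is an orientable cobordism from $\emptyset$ to $S\cap\partial b$. The TQFT of $\mathcal A$, with a dot acting by $x$, assigns to it a vector
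\[
\ev_b(S)\in\mathcal A^{\otimes\pi_0(S\cap\partial b)}.
\]
We use the following standard facts \cite{BN,Kh}. Evaluation is homogeneous and compatible with gluing. An undotted sphere evaluates to zero. A system of discs, with zero or one dot on each, gives a basis. Finally, an annulus evaluates to $1\otimes x+x\otimes1$. Thus we may \emph{cut a neck}: compress an annulus and sum over the two ways of dotting one of the new discs.

\begin{definition}
Let $\cN(b)\subset\cF$ be spanned by the sums $\sum a_iS_i$ such that the $S_i$ are transverse to $b$, agree on a neighbourhood of $M\setminus\Int b$, and satisfy $\sum a_i\ev_b(S_i)=0$. For an open set $O\subset M$ put
\[
\cR(O)=\sum_{b\subset O}\cN(b),\qquad \Phi(O)=\cF/\cR(O).
\]
\end{definition}

Shrinking $b$ slightly shows that $\cN(b)\subset\cR(\Int b)$.

Let $\cU$ be the poset of open subsets of $M$ which are diffeomorphic to a finite, possibly empty, disjoint union of copies of $\R^3$. A compact subset of $U\in\cU$ lies in the interior of a union of balls, one in each component of $U$. Evaluation depends only on the abstract cobordism. Hence
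\begin{equation}\label{trivial}
\text{a diffeomorphism with compact support in $U\in\cU$ acts trivially on $\Phi(U)$.}
\end{equation}

\subsection{The derived skein homology}
For a poset $Y$ and a functor $V$ from $Y$ to abelian groups, let $H_*(Y;V)$ be the homology of the usual complex
\[
C_k(Y;V)=\bigoplus_{y_0\leq\dots\leq y_k}V(y_0).
\]

\begin{definition}
Put $\BN_k(M)=H_k(\cU;\Phi)$, and let $\BN_{k,j}(M)$ be its part of degree $j$.
\end{definition}

This is blob homology written as a homotopy colimit, in the manner of factorization homology \cite{AyF}; see Remark~\ref{MWremark}. The group $\BN_0(M)=\Phi(M)$ is the shaded skein module.

\subsection{Models}
An order-preserving map $p\colon Y'\to Y$ is \emph{cofinal} if each poset $\{y'\mid p(y')\geq y\}$ is contractible. It then induces isomorphisms $H_*(Y';Vp)\cong H_*(Y;V)$. One example is the map $\max\colon\sd Y\to Y$, where $\sd Y$ is the poset of non-empty chains in $Y$.

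We always order the cells of a regular cell complex by \emph{reverse} inclusion. The map sending a cell of a subdivision to its carrier is then cofinal, because closed cells are contractible.

\begin{definition}
A \emph{model} consists of a finite poset $Y$, a functor $V$ on $Y$, an order-preserving map $U\colon Y\to\cU$ and a natural transformation $\nu\colon V\to\Phi U$. It \emph{carries} the classes in the image of the induced map $H_*(Y;V)\to\BN_*(M)$.
\end{definition}

The induced map is unchanged if we pull a model back along a cofinal map. It is also unchanged if we replace $U$ by an order-preserving map $U'$ with $U_y\subset U'_y$ for all $y$. We use both facts freely. The next lemma supplies such enlargements.

\begin{lemma}\label{hull}
For all $n$ and $d$ there is a number $n'$ with the following property. Let $Y$ be a finite poset whose chains have at most $d$ elements. Let $y\mapsto B_y$ be an order-preserving family of finite disjoint unions of balls. Suppose that $K_y$ is contained in the union of $B_y$ and $n$ closed metric balls of radius $\varepsilon$.

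If $\varepsilon$ is small enough in terms of $n$, $d$, $M$ and the set $\{B_y\}$, there is an order-preserving map $W\colon\sd Y\to\cU$ such that
\begin{enumerate}[(i)]
\item $W_\sigma$ contains $K_y$ for all $y\in\sigma$;
\item $W_\sigma$ lies in the union of the $n'\varepsilon$-neighbourhood of $B_{\max\sigma}$ and $n'$ metric balls of radius $n'\varepsilon$.
\end{enumerate}
If all $B_y$ are empty, the $W_\sigma$ can be taken from a finite subset of $\cU$ which depends only on $n$, $d$, $\varepsilon$ and $M$.
\end{lemma}

\begin{proof}
Fix a finite $\varepsilon$-net in $M$. By induction on $|\sigma|$ we choose a number $t\in\varepsilon\Z_{>0}$ and finitely many closed metric balls, with centres in the net and radii in $\varepsilon\Z_{>0}$. The set $W_\sigma$ will be the interior of the union of these balls and the closed $t$-neighbourhood of $B=B_{\max\sigma}$.

Start with the largest $t$ chosen for a proper subchain of $\sigma$, or with $t=\varepsilon$ if $|\sigma|=1$. Take all balls chosen for proper subchains. Add $n$ balls of radius $3\varepsilon$ whose interiors cover $K_{\max\sigma}\setminus B$. Now repeat the following moves.
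\begin{itemize}
\item If two balls of radii $a$ and $a'$ meet, discard the second and give the first the radius $a+2a'$.
\item If a ball of radius $a$ meets the closed $t$-neighbourhood of $B$, discard it and replace $t$ by $t+2a$.
\end{itemize}
Each move enlarges the union, lowers the number of balls, and at most triples the maximum of $t$ and the radii. A chain has fewer than $2^d$ proper subchains. So the number of balls, and the ratios of $t$ and of the radii to $\varepsilon$, stay bounded in terms of $n$ and $d$. At the end the pieces are disjoint, so $W_\sigma\in\cU$ for small $\varepsilon$.
\end{proof}

\section{A small blob complex}\label{secblob}

\subsection{The complex}
A \emph{forest} is a finite set $F$ of balls such that any two are disjoint or one lies in the interior of the other. Let $\cN_2(b)\subset\cN(b)$ be the part supported on surfaces which meet $\partial b$ in \emph{at most two circles}. Put $\cN_2(F)=\bigcap_{b\in F}\cN_2(b)$, with $\cN_2(\emptyset)=\cF$, and
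\[
\cB_k=\bigoplus_{|F|=k}\Lambda^k(\Z^F)\otimes\cN_2(F).
\]
We write elements as sums of terms $F\otimes f$ with $F=b_1\wedge\dots\wedge b_k$. The differential is the alternating sum of the deletions of one ball, and leaves $f$ unchanged. For $U\in\cU$, let $\cB(U)$ be the subcomplex given by the forests contained in $U$.

\begin{lemma}\label{local}
The homology of $\cB(U)$ is $\Phi(U)$, concentrated in degree zero.
\end{lemma}

\begin{proof}
Let $z$ be a cycle of positive degree and fix a component of $U$. In this component choose a ball $\beta$ whose interior contains all balls of $z$ lying there, and to which all surfaces of $z$ are transverse. The cycle splits according to the germs of its surfaces along $\partial\beta$, so we may assume that there is only one germ.

Take a circle of intersection with $\partial\beta$ which is innermost on this sphere. A thin neighbourhood $b$ of the disc which it bounds is disjoint from the balls of $z$, and meets all surfaces of $z$ in the same annulus. Let $P$ be the operator which cuts this neck. It preserves the relations in the balls of $z$, and $f-Pf\in\cN_2(b)$. Thus
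\begin{equation}\label{homotopy}
F\otimes f\longmapsto(b\wedge F)\otimes(f-Pf)
\end{equation}
is a homotopy from $z$ to $Pz$. Repeating this for all circles, we may assume that the surfaces miss $\partial\beta$.

Now let $P$ erase the closed surface inside $\beta$ and multiply by its evaluation. If $F$ has a ball inside $\beta$, then $P$ kills the coefficient of $F$. Otherwise $P$ preserves the relations in the balls of $F$. So \eqref{homotopy} applies with $b=\beta$, and $z$ is homologous to a cycle with no balls in the chosen component. After treating all components we reach zero.

In degree zero, boundaries lie in $\cR(U)$. Conversely, let $f\in\cN(b')$ with $b'\subset U$. The same procedure, with $b'\subset\Int\beta$, reduces $f$ to zero modulo boundaries.
\end{proof}

\subsection{Properties of the complex}
For a cell $e$ of the cube $[0,1]^F$, let $U_e\in\cU$ be the union of the interiors of those $b\in F$ whose coordinate $t_b$ equals $1$ on $e$. This is an order-preserving map on the cells. Let $[F]$ be the image under it of the fundamental chain of the barycentric subdivision of the cube. Each simplex of $[F]$ begins with $\emptyset\in\cU$, so we can define
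\[
\iota\colon\cB\to C_*(\cU;\Phi),\qquad F\otimes f\mapsto[F]\otimes f .
\]
A facet $t_b=1$ contributes nothing to the boundary, because $f$ vanishes in $\Phi(\Int b)$. We orient the cubes so that the facets $t_b=0$ give the differential of $\cB$. Then $\iota$ is a chain map.

\begin{prop}\label{compare}
The map $\iota$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
Let $C(U)$ be the complex of $\Phi$ on the poset $\{U'\in\cU\mid U'\subset U\}$. This poset has a largest element, so $C(U)$ resolves $\Phi(U)$. By Lemma~\ref{local}, $\iota\colon\cB(U)\to C(U)$ is a quasi-isomorphism. It therefore suffices to show that the augmentations
\[
C_*(\cU;\cB(-))\to\cB,\qquad C_*(\cU;C(-))\to C_*(\cU;\Phi)
\]
are quasi-isomorphisms. For the first we need that the poset of all $U$ containing a given forest is contractible. It is directed downwards, since thin neighbourhoods of the union of the forest belong to $\cU$. For the second we need the same for the poset of all $U$ containing a given chain, and this poset has a least element.
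\end{proof}

\begin{remark}\label{MWremark}
Without the restriction to two circles, $\cB$ is the smooth version of the blob complex of \cite{MW}, and the same proofs apply to it. The point of the restriction is that the boundary spheres of $k$ balls meet at most $2k$ components of a surface.
\end{remark}

\subsection{Removing spheres}
An undotted sphere has degree $-2$, so the degree of a surface does not bound its topology. We show that few such spheres are needed. Let $\cB^c\subset\cB$ be the subcomplex supported on surfaces with $\chi_-\leq c$.

\begin{prop}\label{spheres}
Every class in $\BN_{k,j}(M)$ is represented by a cycle in $\cB^{j+4k}_k$. In particular, $\BN_{k,j}(M)=0$ if $j+4k<0$.
\end{prop}

\begin{proof}
Given a forest $F$, call a component of a surface a \emph{free sphere} if it is an undotted sphere which misses $\partial b$ for all $b\in F$. We claim that $\cN_2(F)$ is the direct sum of its parts with a fixed set of free spheres. Indeed, consider a relation in $b$ among surfaces which agree outside $b$. The terms with a free sphere inside $b$ lie in $\cN_2(b)$ individually. So the remaining terms also form a relation, and they all have the same free spheres.

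For an embedded sphere $\Sigma$, let $\cE(\Sigma)\subset\cB$ be the sum of the parts in which $\Sigma$ is free. It is a subcomplex, since deleting a ball keeps $\Sigma$ free. Put $\cE=\sum_\Sigma\cE(\Sigma)$. We show that $\cE\cap\cB^c$ is acyclic for every $c\leq\infty$.

Let $z$ be a cycle in $\cB^c\cap\cE(\Sigma_0)\cap\dots\cap\cE(\Sigma_p)$. As $M$ is irreducible, $\Sigma_0$ bounds a ball. Enlarge it slightly to a ball $\beta$ whose boundary misses all surfaces of $z$ and the boundaries of all balls of $z$. Since $M\neq S^3$, two balls with disjoint boundaries are nested or disjoint. So $\beta$ can be added to each forest of $z$. Each surface of $z$ lies in $\cN_2(\beta)$, because it contains $\Sigma_0$. Hence $z=\partial(\beta\wedge z)$, and all these intersections are acyclic. They are sums of parts of the above decomposition, so the Mayer--Vietoris sequence shows that $\cE\cap\cB^c$ is acyclic.

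Now let $z\in\cB_k$ be a cycle of degree $j$ and put $c=j+4k$. Write $z=z'+z''$, where $z''\in\cE$ and $z'$ has no free spheres. A surface $S$ in $z'$ has at most $2k$ undotted spheres. Thus $j=\deg S\geq\chi_-(S)-4k$, and $z'\in\cB^c$. The chain $\partial z'=-\partial z''$ is a cycle in $\cE\cap\cB^c$, so it equals $\partial e$ for some $e\in\cE_k\cap\cB^c$. Then $z''+e$ is a cycle in $\cE$, hence a boundary. So $z$ is homologous to $z'-e\in\cB^c$.
\end{proof}

\section{Cycles and minimal surfaces}\label{secarea}

\subsection{The min-max theorem}
A \emph{Simon--Smith family} over a compact polyhedron $X$ consists of closed sets $\Sigma_x\subset M$ and finite subsets $P_x\subset\Sigma_x$ of bounded cardinality, with the following properties.
\begin{itemize}
\item The set $\Sigma_x\setminus P_x$ is a smooth surface, possibly empty, which bounds a region in $M\setminus P_x$.
\item The area of $\Sigma_x$ is finite and continuous in $x$.
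\item As $x\to x_0$, the sets $\Sigma_x$ eventually lie in any given neighbourhood of $\Sigma_{x_0}$, and converge to $\Sigma_{x_0}$ smoothly on compact subsets of $M\setminus P_{x_0}$.
\end{itemize}
Its \emph{width} is
\[
\omega=\inf_\psi\max_{x\in X}\area\psi_{x,1}(\Sigma_x),
\]
where $\psi\colon X\times[0,1]\to\Diff(M)$ runs over the continuous maps with $\psi_{x,0}=\mathrm{id}$.

\begin{theorem}[Min-max theorem]\label{minmax}
If $\omega>0$, then $\omega=\sum_im_i\area\Gamma_i$ for disjoint closed connected embedded minimal surfaces $\Gamma_i$ and positive integers $m_i$, where $m_i$ is even if $\Gamma_i$ is non-orientable. Moreover, for some $x$ the surface $\Sigma_x\setminus P_x$ contains pairwise disjoint compact connected subsurfaces as follows: for each orientable $\Gamma_i$ there are $m_i$ with the genus of $\Gamma_i$, and for each non-orientable $\Gamma_i$ there are $m_i/2$ with the genus of its orientation cover.
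\end{theorem}

Existence and regularity go back to Simon and Smith, see \cite{CD}. For several parameters see \cite{CGK}, and for families with singular points over a general complex see \cite{CL}. The topological statement is due to Ketover \cite{Ket}, following \cite{DP}. He shows that, after surgeries, a min-max sequence consists of parallel copies of the $\Gamma_i$ or of their double covers. Removing the surgery discs gives the subsurfaces above. Often only the resulting inequality of genera is quoted. We need the subsurfaces because our surfaces can have many torus components.

\subsection{The family attached to a cycle}\label{family}
Let $z=\sum a_{F,S}\,F\otimes S$ be a cycle in $\cB_k$. Take one cube $[0,1]^F$ for each pair $(F,S)$ with $a_{F,S}\neq0$. View a point $t$ of this cube as a function on all balls, equal to zero outside $F$. Identify $t$ in the cube of $(F,S)$ with $t'$ in the cube of $(F',S')$ if $t=t'$ and the surfaces $S$, $S'$ agree outside $\bigcup_{t_b=1}\Int b$. The result is a finite regular cell complex $X$ of dimension at most $k$.

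For a cell $e$ of $X$, let $V(e)\subset\Phi(U_e)$ be spanned by the surfaces $S$ whose cubes contain $e$. This defines a model on the cells of $X$. Sum the subdivided cubes with the coefficients $a_{F,S}S$. The boundary of this chain vanishes on the facets $t_b=0$, since $\partial z=0$. It vanishes on the facets $t_b=1$, since the coefficient of $F$ lies in $\cN(b)$. So it is a cycle, and it maps to $\iota z$. Hence this model carries the class $[z]$.

For each ball $b$ of $z$ choose a slightly larger ball $b^+$. Do this so that, within each forest, disjoint balls have disjoint enlargements and $b\subset\Int b'$ implies $b^+\subset\Int b'$. Choose coordinates in which $b$ and $b^+$ are concentric Euclidean balls. Let $q_{b,1}\colon M\to M$ be a smooth radial map which is the identity outside $b^+$, collapses $b$ to its centre, and maps $M\setminus b$ diffeomorphically to the complement of the centre. In these coordinates put
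\[
q_{b,s}=(1-s)\,\mathrm{id}+s\,q_{b,1}.
\]
This is a diffeomorphism for $s<1$. For $t\in[0,1]^F$ let $q_t$ be the composite of the maps $q_{b,t_b}$, where inner balls act first. If $x\in X$ is represented by $t$ in the cube of $(F,S)$, set
\[
P_x=q_t\Big(\bigcup_{t_b=1}b\Big),\qquad\Sigma_x=q_t(S)\cup P_x .
\]

These sets depend only on $x$, and $|P_x|\leq k$. The map $q_t$ depends smoothly on $t$ and is a diffeomorphism over $M\setminus P_x$. The area of $\Sigma_x$ is the integral of the Jacobian of $q_t|_S$, so it is continuous. We have thus defined a Simon--Smith family. Denote its width by $\omega(z)$.

\begin{prop}\label{width}
Let $M$ be hyperbolic with injectivity radius $\rho$, and let $z\in\cB^c_k$ be a non-zero cycle. Then $\omega(z)\leq2\pi c$. If $c<\cosh\rho-1$, then $\omega(z)=0$.
\end{prop}

\begin{proof}
Suppose that $\omega(z)>0$ and apply Theorem~\ref{minmax}. A minimal surface in $M$ has curvature at most $-1$, so $\area\Gamma_i\leq-2\pi\chi(\Gamma_i)$. Consequently the genera $g_l$ of the subsurfaces in the theorem are at least two, and
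\[
\omega(z)\leq2\pi\sum_l(2g_l-2).
\]
The surface $\Sigma_x\setminus P_x$ is diffeomorphic to an open subset of a surface $S$ of $z$. The genera of disjoint subsurfaces of a component of $S$ add up to at most the genus of that component. Hence $\sum_l(2g_l-2)\leq\chi_-(S)\leq c$.

By the monotonicity formula in hyperbolic space \cite{And}, each $\Gamma_i$ has area at least $2\pi(\cosh\rho-1)$. This gives the last claim.
\end{proof}

\subsection{Sliding a cycle along isotopies}
Theorem~\ref{minmax} moves surfaces continuously, whereas $\cF$ is discrete. We return to a model by breaking the isotopies into pieces with small support. This device is adapted from \cite[Appendix B]{MW}.

\begin{prop}\label{slide}
For each $k$ there is a number $n_k$ with the following property. Let $z\in\cB_k$ be a cycle, and let $A>\omega(z)$ and $r>0$. Then $[z]$ is carried by a model $(Y,V,U,\nu)$ such that
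\begin{enumerate}[(i)]
\item chains in $Y$ have at most $k+1$ elements;
\item each $U_y$ is covered by $n_k$ metric balls of radius $r$;
\item the image of each $\nu_y$ is spanned by surfaces of area less than $A$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\psi$ with $\area\psi_{x,1}(\Sigma_x)<A$ for all $x$. For small $\eta>0$ define a continuous family of diffeomorphisms over $Z=X\times[0,1]$ by
\[
g_{x,s}=\psi_{x,s}\circ q_{s(1-\eta)t(x)} .
\]
By compactness we can choose $\eta$ so that the following hold:
\begin{equation}\label{good}
\begin{aligned}
\area g_{x,1}(S)&<A&&\text{if $x$ lies in the cube of $(F,S)$},\\
\operatorname{diam}g_{x,1}(b)&<r/2&&\text{if $t_b(x)=1$}.
\end{aligned}
\end{equation}
After reparametrizing $s$, we may assume that $g_{x,s}=\mathrm{id}$ for $s\leq1/2$.

\emph{Discretization.} Choose a small $\varepsilon>0$ and a finite smooth partition of unity $\{\varphi_a\}$ on $M$, with each support contained in a metric ball of radius $\varepsilon$. Triangulate $Z$ compatibly with its cells and embed it linearly in some $\R^m$. Choose a small $\delta>0$. For each $a$ take a translate of the cubical grid of mesh $\delta$ in $\R^m$. For generic translates, each point of $Z$ lies on at most $k+1$ of the hyperplanes of all these grids.

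The hyperplanes subdivide $Z$. Let $Y'$ be the poset of open cells of this subdivision. For $y\in Y'$, let $I(y)$ be the set of those $a$ for which $y$ lies in a hyperplane of the grid $a$. Then $|I(y)|\leq k+1$.

In each half-open cube of the grid $a$ which meets $Z$, choose a point of $Z$. Let $p_a(y)$ be the point chosen in the cube containing $y$. Embed $M$ in a Euclidean space, let $\Pi$ be the projection of a tubular neighbourhood, and put
\[
h_y(u)=\Pi\Big(\sum_a\varphi_a(u)\,g_{p_a(y)}(u)\Big),\qquad u\in M .
\]
For fixed $\varepsilon$ and $\delta\to0$, the $C^1$ distance between $h_y$ and $g_p$ tends to zero, uniformly for $y\in Y'$ and $p\in y$. In particular $h_y$ is a diffeomorphism. If $y'$ is a face of $y$, then $p_a(y)=p_a(y')$ for $a\notin I(y')$. So $h_y$ and $h_{y'}$ agree outside the supports of the $\varphi_a$ with $a\in I(y')$.

\emph{A model over $Z$.} Let $e(y)$ be the cell of $X$ over which $y$ lies, and put
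\[
B_y=\bigcup_{t_b=1\text{ on }e(y)}b,\qquad K_y=B_y\cup\bigcup_{a\in I(y)}\operatorname{supp}\varphi_a .
\]
Lemma~\ref{hull} gives $W\colon\sd Y'\to\cU$, with $n'$ depending only on $k$. The smallness of $\varepsilon$ which it requires does not depend on $\delta$.

Write $h_\sigma=h_{\max\sigma}$. For $\tau\subset\sigma$, the diffeomorphism $h_\sigma^{-1}h_\tau$ has compact support in $W_\sigma$. Hence $\sigma\mapsto h_\sigma(W_\sigma)$ is order-preserving. By \eqref{trivial}, the maps
\[
V(e(\max\sigma))\longrightarrow\Phi(W_\sigma)\xrightarrow{\ h_\sigma\ }\Phi(h_\sigma(W_\sigma))
\]
form a natural transformation. We have obtained a model on $\sd Y'$.

\emph{Its two ends.} Let $Y'_s\subset Y'$ consist of the cells in $X\times\{s\}$, for $s=0,1$. The maps from $Y'$, $Y'_0$ and $Y'_1$ to the cells of $X$ are all cofinal, because the preimages of closed cells are contractible. So the restrictions of the model to $\sd Y'_0$ and $\sd Y'_1$ carry the same classes. On $Y'_0$ we have $h_y=\mathrm{id}$, so this restriction is an enlargement of a pullback of the model in Section~\ref{family}. Therefore the restriction to $Y=\sd Y'_1$ carries $[z]$.

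It satisfies (i) since $\dim X\leq k$. Take first $\varepsilon$ and then $\delta$ sufficiently small. Then \eqref{good} and Lemma~\ref{hull}(ii) give (ii) with $n_k=k+n'$, and \eqref{good} gives (iii).
\end{proof}

\section{Finiteness of the skein homology}\label{secfinite}

\subsection{Local operators}
A \emph{local operator} in a ball $D$ is an endomorphism $R$ of $\cF$ which modifies each surface $S$ only in a compact subset of $\Int D$, by a rule depending only on $S\cap D$, and which satisfies $RS-S\in\cR(\Int D)$. No continuity in $S$ is required.

\begin{lemma}\label{standard}
Let $r,A>0$. There are local operators $R_1,\dots,R_l$, in balls $D_1,\dots,D_l$ of diameter less than $r$, with the following properties.
\begin{enumerate}[(i)]
\item The list of balls consists of four consecutive groups, and the balls in each group are disjoint.
\item There is a finite set $\mathcal S$ of surfaces such that $R_l\cdots R_1S$ lies in the span of $\mathcal S$ whenever $\area S<A$.
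\end{enumerate}
If $A$ is small enough in terms of $r$, we can take $\mathcal S$ to consist of the two empty surfaces.
\end{lemma}

\begin{proof}
Fix a sufficiently fine smooth triangulation. We use one ball for each simplex, grouped by dimension. After step $i$ there will be only finitely many possibilities for the surface on a fixed open neighbourhood $N_i$ of the $i$-skeleton. Each choice below is made once for every possible intersection of a surface with the ball in question. If that intersection does not have the form described, the operator does nothing.

\emph{Step 0.} This is the averaging argument of Federer and Fleming \cite{FF}. Identify a small ball $D$ about a vertex with the Euclidean ball of radius $5$. Let $p\notin S$ be a point of the open unit ball. There is a diffeomorphism, radial about $p$ and supported in $B(p,4)$, which pushes $S$ out of $B(p,2)$ and has derivative of norm at most $4/|u-p|$ at each $u\in S\cap B(p,4)$. The average over $p$ of $\int_{S\cap D}|u-p|^{-2}$ is at most a constant times $\area(S\cap D)$. So we can choose $p$ such that the area grows by a bounded factor. The new surface misses the union $N_0$ of the open unit balls.

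\emph{Step 1.} For each edge $\tau$ choose closed intervals $\tau''\subset\Int\tau'$ and $\tau'\subset\Int\tau$ with $\tau\setminus\Int\tau''\subset N_0$. Choose disjoint thin tubes $D=\tau'\times D^2$ with $(\tau'\setminus\Int\tau'')\times D^2\subset N_0$. We take the discs $\{t\}\times D^2$ transverse to the adjacent triangles.

By the area formula and Sard's theorem, some segment $\tau'\times\{u\}$ with $u\in\frac12D^2$ meets the surface transversally in $n\leq CA$ undotted points. Here $C$ does not depend on $S$ or $A$. Move this segment to the core, and stretch a thin neighbourhood of it, keeping the surface over $\Int\tau''$. We can arrange that the surface meets $\tau'\times\frac12D^2$ in $n$ undotted discs $\{t_i\}\times\frac12D^2$, at heights depending only on $n$.

To define $N_1$, remove the sets $\tau''\times D^2$ from $N_0$ and add the interiors of the sets $\tau'\times\frac12D^2$. On $N_1$ the surface is determined by the numbers $n$ and the shading.

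\emph{Step 2.} For each triangle $\tau$ choose discs $\tau''\subset\Int\tau'$ and a thin ball $D=\tau'\times[-1,1]$ in the same way, with $N_1$ in place of $N_0$. Only finitely many discs can occur in Step 1. They are disjoint and transverse to $\tau$. So we can choose $\partial\tau''$ transverse to them, and choose the product structure so that they are vertical over $\tau'\setminus\Int\tau''$.

Perturb the surface to meet $\tau''$ in arcs and circles without dots. Cut the necks along the circles, innermost first. Isotope the arcs to a fixed system which depends only on the given surface near $\partial\tau''$ and on the matching of the endpoints. Then stretch, so that the surface is an undotted product over $[-\frac12,\frac12]$. All this takes place inside $\tau''\times(-1,1)$. Define $N_2$ as we defined $N_1$. There are finitely many matchings, and so finitely many possibilities on $N_2$.

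\emph{Step 3.} In the interior of each tetrahedron $\tau$ choose a ball $D$ with $\tau\setminus\Int D\subset N_2$, transverse to all these possibilities. For each of them fix a system of discs in $D$ which continues the surface near $\partial D$. Replace the surface in $D$ by the combination of dottings of this system which has the same evaluation. This proves (ii).

If $CA<1$, then all the numbers $n$ vanish. No arcs or discs then occur in Steps 2 and 3, and the resulting surfaces are empty.
\end{proof}

\subsection{Main theorem}
The next result holds for any Riemannian metric.

\begin{theorem}\label{compact}
Fix $k$ and $A>0$. The classes of all cycles $z\in\cB_k$ with $\omega(z)<A$ lie in a finitely generated subgroup of $\BN_k(M)$. If $\omega(z)=0$, then $[z]=0$ for $k>0$, and $[z]$ is a combination of the empty surfaces for $k=0$.
\end{theorem}

\begin{proof}
Choose $r$ so small that both applications of Lemma~\ref{hull} below are allowed. This condition depends only on $k$ and $M$. Take the operators and the set $\mathcal S$ from Lemma~\ref{standard}. For an open set $O$, write $O^{+s}$ for its open $s$-neighbourhood.

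An operator $R_i$ preserves $\cR(O)$ if $D_i$ misses $O$. If $D_i$ meets $O$, then $R_i$ is the identity modulo $\cR(O^{+r})$. Operators in the same group commute, so a product of operators from one group maps $\cR(O)$ into $\cR(O^{+r})$. Hence
\begin{equation}\label{spread}
R_i\cdots R_1\,\cR(O)\subset\cR(O^{+4r})\qquad\text{for }0\leq i\leq l .
\end{equation}

Let $\omega(z)<A$, and let $(Y,V,U,\nu)$ be the model from Proposition~\ref{slide}. Each $U_y^{+4r}$ is covered by $n_k$ balls of radius $5r$. Lemma~\ref{hull} gives a map $W\colon\sd Y\to\cU$ with $W_\sigma\supset U_{\max\sigma}^{+4r}$. Its values lie in a finite set $\mathcal W$ which does not depend on $z$. By \eqref{spread} we obtain natural transformations
\[
\nu^i_\sigma=R_i\cdots R_1\circ\nu_{\max\sigma}\colon V(\max\sigma)\longrightarrow\Phi(W_\sigma).
\]
The model given by $\nu^0$ carries $[z]$.

We claim that $\nu^{i-1}$ and $\nu^i$ induce the same map to $\BN_*(M)$. Apply Lemma~\ref{hull} to the sets $W_\sigma\cup D_i$. After passing to $\sd\sd Y$, it enlarges $W$ to a family all of whose members contain $D_i$. The two transformations then coincide, since $R_i$ is the identity modulo $\cR(\Int D_i)$. This proves the claim.

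Thus the model given by $\nu^l$ carries $[z]$. By Proposition~\ref{slide}(iii), the class is represented in $C_k(\cU;\Phi)$ by a combination of the elements
\[
(W_0\subset\dots\subset W_k)\otimes S,\qquad W_i\in\mathcal W,\quad S\in\mathcal S .
\]
There are finitely many of these, and they do not depend on $z$. The cycles in their span form a finitely generated group. This proves the first statement.

If $\omega(z)=0$, we may take $A$ so small that $\mathcal S$ consists of the empty surfaces. These two are linearly independent in every $\Phi(U)$. Indeed, send a surface contained in $U$ to its evaluation times the empty surface with the same shading outside $U$, and send all other surfaces to zero. This map kills $\cR(U)$. So $[z]$ comes from the homology of $\cU$ with constant coefficients $\Z^2$. Since $\cU$ has a least element, this homology is concentrated in degree zero.
\end{proof}

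\begin{proof}[Proof of Theorem~\ref{main}]
A closed hyperbolic 3-manifold is irreducible and is not $S^3$. Put $c=j+4k$. By Proposition~\ref{spheres} we may assume $c\geq0$, and each class in $\BN_{k,j}(M)$ is represented by a cycle $z\in\cB^c_k$. Proposition~\ref{width} gives $\omega(z)\leq2\pi c$. Theorem~\ref{compact}, with $A=2\pi c+1$, now shows that $\BN_{k,j}(M)$ is contained in a finitely generated abelian group. This proves (i).

If $c<\cosh\rho-1$, then $\omega(z)=0$. The empty surfaces have degree zero, so (ii) follows from the second part of Theorem~\ref{compact}.
\end{proof}

\begin{remark}
So far the shading was needed only to know that our surfaces bound regions. The same proof therefore applies to the summand of the unshaded theory given by surfaces which are null-homologous modulo $2$. For a $\Z/2$-homology sphere this is the whole derived Asaeda--Frohman module.
\end{remark}

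\subsection{A conjecture about the Euler characteristic}
Both the bound in Proposition~\ref{spheres} and the scale $r$ in Theorem~\ref{compact} depend on $k$. We expect that this dependence can be removed.

\begin{conjecture}
Let $M$ be closed, oriented and hyperbolic. For each $j$, only finitely many of the groups $\BN_{k,j}(M)\otimes\mathbb Q$ are non-zero.
\end{conjecture}

\section{Examples}\label{secex}

\subsection{A deformation}
To detect classes we use Lee's deformation \cite{Lee}. Replace $\mathcal A$ by $\R[H][x]/(x^2-H)$, with $\deg H=4$ and the same trace, and write $\Phi^H$ and $\BN^H$ for the results. Neck cutting is unchanged, undotted spheres still vanish, and scalars have non-negative degree. So Section~\ref{secblob} applies, and $\BN^H_{k,j}(M)=0$ for $j<-4k$.

An element vanishes in $\Phi^H(U)$ exactly when its evaluation in a sufficiently large system of balls in $U$ vanishes. These evaluations are surjections onto free modules, and they reduce modulo $H$ to the undeformed ones. Hence $H$ acts injectively on $\Phi^H(U)$, with cokernel $\Phi(U)\otimes\R$. By the long exact sequence,
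\begin{equation}\label{lowest}
\text{the lowest non-zero graded piece of $\BN^H_k(M)$ embeds in $\BN_k(M)\otimes\R$.}
\end{equation}

Write $H=h^2$. A \emph{signing} $s$ of a surface $S$ assigns a sign $s(S')$ to each component $S'$. Let $S^s$ be the 2-cycle obtained by multiplying the boundary orientation of the shaded region by these signs. Put
\[
\wt(S,s)=\prod_{S'}\big(s(S')h\big)^{\#\{\text{dots on }S'\}}\big(2s(S')h\big)^{-\chi(S')/2}.
\]
For a function $\phi$ on signed surfaces, let $\langle\phi\rangle(S)=\sum_s\wt(S,s)\phi(S,s)$.

Let $e_\pm=\frac12(1\pm x/h)$. A connected surface of genus $g$ with $d$ dots and $n$ boundary circles evaluates to
\[
\sum_{s=\pm1}(sh)^d(2sh)^{g+n-1}e_s^{\otimes n}.
\]
Comparing this with the weights, we see that
\begin{equation}\label{kills}
\langle\phi\rangle\text{ kills a relation in $b$ if $\phi$ depends only on the signed surface outside $\Int b$.}
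\end{equation}

\subsection{Manifolds containing a torus}

\begin{prop}
If $M$ contains a non-separating torus $T$, then $\BN_{0,0}(M)$ has infinite rank.
\end{prop}

\begin{proof}
Let $\phi(S,s)=e^{[S^s]}$ in the group ring of $H_2(M;\Z)$. By \eqref{kills}, $\langle\phi\rangle$ is defined on $\BN^H_0(M)$. It sends $2n$ parallel copies of $T$, with alternating shading, to $(e^{[T]}+e^{-[T]})^{2n}$. These elements are linearly independent. Now apply \eqref{lowest}.
\end{proof}

\subsection{A class in homological degree one}

\begin{prop}
If $M$ has Heegaard genus $g$, then $\BN_{1,j}(M)$ has positive rank for some $j\leq2g$.
\end{prop}

\begin{proof}
For each ball $b$ and each oriented curve system $\gamma\subset\partial b$, fix a 2-chain $C_\gamma$ in $b$ with boundary $\gamma$. Let $\phi_b(S,s)$ be the volume of the 3-chain in $b$ bounded by $S^s\cap b-C_\gamma$, where $\gamma=\partial(S^s\cap b)$. Define a cochain on the deformed complex $\cB$ by
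\[
\mu(b\otimes f)=\langle\phi_b\rangle(f).
\]
If $b$ and $b'$ are disjoint, then $\langle\phi_b\rangle$ kills the relations in $b'$, by \eqref{kills}. If $b\subset\Int b'$, then $\langle\phi_{b'}-\phi_b\rangle$ kills the relations in $b$. Thus $\mu$ is a cocycle.

Take a shaded Heegaard surface $S$ of even genus $g'\leq g+1$. Let $O_1$ and $O_2$ be open regular neighbourhoods of its handlebodies. Inside $O_i$, cut $g'$ necks and then evaluate the remaining dotted spheres. This reduces $S$ to $\epsilon((2x)^{g'})=0$. It therefore gives a 1-chain $y_i$ with $\partial y_i=S$, all of whose balls and surfaces lie in $O_i$.

For a signed surface in $O_i$, let $\phi_i$ be the volume of the compact 3-chain in $O_i$ which it bounds. Applying \eqref{kills} to $\phi_i-\phi_b$ gives $\mu(y_i)=\langle\phi_i\rangle(S)$. Hence the cycle $y_1-y_2$, which has degree $2g'-2\leq2g$, satisfies
\[
\mu(y_1-y_2)=\pm\sum_{s=\pm1}(2sh)^{g'-1}s\vol M=\pm2(2h)^{g'-1}\vol M\neq0 .
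\]
The claim follows from \eqref{lowest}.
\end{proof}

For hyperbolic $M$, the least $j$ with $\BN_{1,j}(M)\neq0$ thus lies between $\cosh\rho-5$ and $2g$.

\end{document}
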